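\documentclass[12pt]{iopart}
\usepackage{amssymb}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\letter{Stationary states of the iso-kinetic Lorentz gas throughout its hyperbolic regime}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A conformal map turns the thermostatted Lorentz gas into a billiard with straight trajectories, which is dispersing as long as the field is smaller than the inverse radius of the disks. Its stationary state has so far been constructed for small fields only. We treat the whole range. Almost every trajectory is described by one of finitely many SRB measures. Each of them carries a strictly positive current and contracts phase-space volumes at a rate equal to the field times that current. Uniqueness can fail: for every non-zero field in the range, there are arrays of identical disks with arbitrarily many stationary states, which have distinct currents and violate the steady-state fluctuation relation.
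\end{abstract}

\maketitle

\nosections

Deterministic thermostats make it possible to describe a non-equilibrium stationary state as an invariant measure of a reversible dynamical system. In this description the relevant measures are those of Sinai, Ruelle and Bowen (SRB), entropy production is the contraction of phase-space volumes \cite{R96}, and its fluctuations obey the symmetry of Gallavotti and Cohen \cite{GC95}. The periodic Lorentz gas with an external field and a Gaussian thermostat, introduced by Moran and Hoover \cite{MH87}, is one of the few mechanical models on which these ideas can be tested rigorously.

For a sufficiently small field, Chernov {\em et al.} \cite{CELS93} proved that this model has a unique stationary state, which obeys Ohm's law. Their results were extended to general small forces \cite{C01,CZZ13} and to infinite horizon \cite{CD09}, and Demers, Rey-Bellet and Zhang \cite{DRZ18} established the steady-state fluctuation relation. All these works perturb the equilibrium billiard, and the admissible size of the field is left unspecified.

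Much less is known at finite field. Building on the Hamiltonian formulation of Dettmann and Morriss \cite{DM96}, Wojtkowski \cite{W00,W02} straightened the trajectories by a conformal map. He showed that a gas of disks of radius $\sigma$ in a field $\epsilon$ is uniformly hyperbolic when $\epsilon\sigma<1$, and that this inequality is sharp. Barra and Gilbert \cite{BG07} observed that, in the straightened billiard, contraction occurs at the periodic boundaries only, at the rate $\epsilon J_c$, where $J_c$ is the current per collision. Their discussion of the hyperbolic regime takes for granted that the stationary state exists and that $J_c>0$. It has also been argued that the conformal map guarantees ergodicity in this regime when the horizon is finite \cite{D14}. To our knowledge, none of these properties has been proved beyond small fields. Positivity of entropy production is known without a smallness assumption for Anosov thermostats on closed surfaces \cite{DP07}, but those systems have no collisions.

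In what follows, we prove existence and positivity in the whole hyperbolic regime, and we show that ergodicity is false in general. The main observation is that the straightened billiard preserves an infinite measure, to which Hopf's argument applies whatever the field. This rules out a vanishing current. Several of our tools are adapted from earlier work: the sets of slow approach to singularities and the finiteness of SRB measures from Pesin and Sataev \cite{P92,S92}, the growth lemma and Sinai's local ergodic theorem from the theory of billiards \cite{S70,CM06}, its use in infinite measure from Lenci \cite{L03}, and densities of bounded variation from Lasota and Yorke \cite{LY73}. Since the billiard versions assume an invariant Liouville measure or a small perturbation of it, we prove what we need.

We consider a periodic array of disjoint compact scatterers in the plane, finitely many per cell, each bounded by a simple closed $C^3$ curve. The lattice is arbitrary and the field $\epsilon>0$ points along the $x$-axis. Collisions are elastic, and between them
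\begin{equation}
\dot x=\cos\theta,\qquad \dot y=\sin\theta,\qquad \dot\theta=-\epsilon\sin\theta .
\label{motion}
\end{equation}
Let $\kappa$ be the curvature of a scatterer and $n_x$ the $x$-component of its outward normal. We make two assumptions. The first is Wojtkowski's condition, which defines the hyperbolic regime,
\begin{equation}
K\equiv\kappa+\epsilon n_x>0 .
\label{convex}
\end{equation}
The second is that {\em every horizontal line meets the interior of a scatterer}. For disks, Eq.~(\ref{convex}) reads $\epsilon\sigma<1$. The channel of \cite{BG07} unfolds to a triangular lattice of unit spacing, and is covered for all $\sqrt3/4<\sigma<1/2$ and $0<\epsilon<1/\sigma$.

A collision is specified by $z=(r,\alpha)$, where $r$ is the counterclockwise arc-length on a scatterer and $\alpha\in[-\pi/2,\pi/2]$ is the angle from the normal to the outgoing velocity. Modulo the lattice, these points form a finite union $M$ of cylinders. Let $T:M\to M$ map a collision to the next one, tangencies included. It is reversible: $T^{-1}=ITI$ with $I(r,\alpha)=(r,-\alpha)$. We write $\tau$ for the time of flight and $X_n$ for the displacement along $x$ after $n$ flights. The basin of a measure $\mu$ is the set of points at which the time average of every continuous function converges to its $\mu$-average. Our results are the following.

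\medskip\noindent
(A) {\em There are finitely many ergodic SRB measures $\mu_1,\dots,\mu_k$, the stationary states, whose basins have positive area and cover $M$ up to a set of zero area.}

\medskip\noindent
(B) {\em Each stationary state $\mu$ is singular with respect to area. Its current and its Lyapunov exponents $\lambda_+>0>\lambda_-$ satisfy}
\begin{equation}
J_c\equiv\int X_1\,d\mu>0,\qquad -\lambda_+-\lambda_-=\epsilon J_c .
\label{main}
\end{equation}
{\em Every trajectory in its basin has the drift velocity $J_t=J_c/\int\tau\,d\mu>0$.}

\medskip\noindent
(C) {\em Given $\epsilon,\sigma>0$ with $\epsilon\sigma<1$ and an integer $k$, there is an array of disks of radius $\sigma$, satisfying both assumptions, which has at least $k$ stationary states with pairwise distinct $J_c$ and pairwise distinct $J_t$.}

\medskip
Throughout, $C$ and $c$ denote positive constants which depend only on the array and the field.

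We first collect the consequences of the conformal map
\begin{equation}
x+\imath y\mapsto\epsilon^{-1}\{\exp[\epsilon(x+\imath y)]-1\}.
\end{equation}
It multiplies lengths by $e^{\epsilon x}$ and takes a free flight to a segment of direction $\phi=\theta+\epsilon y$, a conserved quantity \cite{W00,BG07}. The boundary of a scatterer goes to a closed curve of curvature $e^{-\epsilon x}K>0$ and total curvature $\oint K\,dr=2\pi$, which is therefore strictly convex. A free trajectory which leaves a scatterer thus never returns to it, and $\tau$ is bounded from below. It is also bounded from above. Indeed, continue a free trajectory through the scatterers. Its limit set on the torus contains a horizontal line, so it enters the interior of a scatterer, and by compactness it does so in bounded time.

The straightened billiard preserves the measure $e^{\epsilon x}\cos\alpha\,dr\,d\alpha$. Hence $T^n$ has Jacobian $e^{-\epsilon X_n}$ with respect to $dm=\cos\alpha\,dr\,d\alpha$, which gives the transient fluctuation identity (see \cite{DRZ18})
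\begin{equation}
\int e^{-\epsilon X_n}\,dm=m(M).
\label{transient}
\end{equation}

Consider now a curve in $M$, {\em i.~e.} a front of trajectories. Since $dy=n_x\,dr$ on a scatterer, the outgoing and incoming directions vary along the curve by $d\phi^\pm=K\,dr\pm d\alpha$. Let $e^{\epsilon x}\rho$ be the radius of curvature of the straightened incoming front. Then
\begin{equation}
\frac{d\alpha}{dr}=K+\frac{\cos\alpha}{\rho},\qquad
\left|\frac{d\phi^-}{d\phi^+}\right|=g\equiv\frac{\cos\alpha}{\cos\alpha+2K\rho},
\label{slope}
\end{equation}
and the outgoing front has radius $e^{\epsilon x}g\rho$. During a flight, $d\phi$ is constant and the radius increases by the length $s$ of the straightened segment. With an index 1 for the next collision,
\begin{equation}
\rho_1=\ell+q\,g\rho,\qquad \ell=s\,e^{-\epsilon x_1},\qquad q=e^{-\epsilon X_1}.
\label{radius}
\end{equation}
The factors $\ell$ and $q$ are bounded above and below. For a given pair of scatterers, they are Lipschitz functions of the two ends of the flight.

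Since $g\rho\le1/(2K_{\min})$, Eq.~(\ref{radius}) preserves the interval between $\rho_-=\inf\ell$ and $\rho_+=\sup[\ell+q/(2K_{\min})]$. On it, $\partial\log\rho_1/\partial\log\rho=g(1-\ell/\rho_1)\le\beta\equiv1-\rho_-/\rho_+$. Two flights between the same scatterers, whose initial and final points in $M$ are at distances $d_0$ and $d_1$, therefore satisfy
\begin{equation}
|\log\rho_1-\log\rho_1'|\le\beta\,|\log\rho-\log\rho'|+C(d_0+d_1).
\label{rec}
\end{equation}

We call {\em u-curve} a curve obeying Eq.~(\ref{slope}) along which $\rho\in[\rho_-,\rho_+]$ and $\log\rho$ is $L$-Lipschitz. Its length $|W|$ is measured by $|d\phi^+|$, and $\nu_W$ denotes the corresponding measure on $W$. Slopes lie between two positive constants, so the length of a u-curve is bounded and comparable to the distance between its ends. Being an angle, this length is insensitive to the dilations of the straightened billiard, and $T$ stretches it by the factor
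\begin{equation}
1/g_1\ge\Lambda\equiv1+2K_{\min}\rho_->1 .
\end{equation}
By Eq.~(\ref{rec}), the image of a u-curve has Lipschitz constant at most $\beta L+C$. We fix $L$ so large that the smooth pieces of this image are again u-curves.

With end points included and single points allowed, the u-curves form a compact space. Each can be extended, with constant $\rho$, up to $\partial M$. Those with $\rho\equiv\rho_-$ form a $C^1$ foliation $\{W_t\}$ of $M$, and area is comparable to $d\nu_{W_t}dt$. The images of u-curves under $I$ are called {\em s-curves}; they have the same properties with respect to $T^{-1}$.

The map $T$ is a local diffeomorphism off the closed set $S=\partial M\cup T^{-1}\partial M$. To describe $S$, take any $z\in M$. Its free trajectory touches a bounded number of scatterers $\Gamma_1,\dots,\Gamma_j$ tangentially, possibly none, before it enters a scatterer $\Gamma_{j+1}$. Trajectories starting in a small neighbourhood $V$ of $z$ can hit only these. The signed distance from the straightened ray to $\Gamma_i$, $i\le j$, has differential $\pm(e^{\epsilon x}\cos\alpha\,dr+s\,d\phi^+)$ at $z$, with $s>0$. In $V$, this distance is thus strictly monotone along u-curves and vanishes on a curve of negative slope. By compactness, $S$ is contained in $\partial M$ and finitely many curves of negative slope. Consequently, a u-curve meets the $\delta$-neighbourhood of $S$ in a length at most $C\delta$.

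We show that stretching prevails over cutting. {\em For every u-curve $W$ and every $n$,}
\begin{equation}
T^n_*\nu_W=\int\nu_{W'}\,d\omega_n(W'),\qquad \|\omega_n\|\le\beta_1^n+C|W|,
\label{growth}
\end{equation}
{\em where $\beta_1<1$, and $\omega_n$ is a positive measure, of total mass $\|\omega_n\|$, carried by images of sub-arcs of $W$ under $T^n$.}

Suppose first that $W\subset V$. By the monotonicity just noted, the points of $W$ which hit $\Gamma_i$ form an arc, and $T_*\nu_W$ has density $g$ on its image. As $V$ shrinks, these images become short and, for $i\le j$, nearly tangential, so that $g\to0$ on them. On the last one, $g\le1/\Lambda$. Moreover $g$ is uniformly Lipschitz along u-curves. The total variation of the densities, counting their jumps to zero at the ends, is therefore at most $2\beta_1$ for small $V$, with $\beta_1=(1+\Lambda^{-1})/2$.

Now $g$ is the integral over $u>0$ of the indicator functions of the sets $\{g>u\}$, and the number of arcs in these sets integrates to half the total variation. This represents $T_*\nu_W$ as in Eq.~(\ref{growth}), with $\|\omega_1\|\le\beta_1$. By compactness, the same holds for all u-curves shorter than some $\delta_0$. Any other u-curve $W'$ can be cut into at most $1+|W'|/\delta_0$ such arcs. Since $\int|W'|\,d\omega_n=|W|$, we get $\|\omega_{n+1}\|\le\beta_1(\|\omega_n\|+|W|/\delta_0)$, and Eq.~(\ref{growth}) follows.

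In particular, uniformly in $n$ and $W$,
\begin{equation}
|\{z\in W:\dist(T^nz,S)<\delta\}|\le C\delta .
\label{near}
\end{equation}
Put $\zeta=\Lambda^{-1/2}$, and let $G_\delta$ be the closed set of points such that $\dist(T^nz,S)\ge\delta\zeta^n$ for all $n\ge0$. Summing Eq.~(\ref{near}) over $n$ gives
\begin{equation}
|W\setminus G_\delta|\le C\delta .
\label{good}
\end{equation}

We turn to stable manifolds. Fix a small constant $a$, and call $z'$ a {\em $\delta$-companion} of $z\in G_\delta$ if $\dist(T^nz,T^nz')\le a\delta\Lambda^{-n}$ for all $n\ge0$. The two trajectories then hit the same sequence of scatterers. {\em Each $z\in G_\delta$ is the centre of an s-curve $\gamma_\delta(z)$ of half-length $c\delta$, which consists of companions and whose forward images are s-curves.}

To construct it, take an s-curve of half-length $c\delta\Lambda^{-n}$ centred at $T^nz$. Pull it back step by step, keeping at time $j$ the arc of half-length $c\delta\Lambda^{-j}$ around $T^jz$. This arc is always available, because $T^{-1}$ stretches s-curves by at least $\Lambda$, and a preimage can be cut only where it reaches $S$, at distance at least $\delta\zeta^j$. A limit of these curves as $n\to\infty$ is $\gamma_\delta(z)$. Time reversal defines in the same way sets $G^-_\delta=IG_\delta$, past companions, and u-curves made of them.

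We need absolute continuity in the following form. {\em Let $W$, $W'$ be u-curves. If every point of $E\subset W\cap G_\delta$ has a $\delta$-companion in $E'\subset W'$, then}
\begin{equation}
|E|\le C|E'|,
\label{hol}
\end{equation}
{\em where $|\cdot|$ is outer length and $C$ does not depend on $\delta$.}

Consider first two orbits on u-curves, whose distances $d_j$ at times $j\le n$ are at most half the distance $h_j$ from the first orbit to $S$. Since $\cos\alpha_j\ge ch_j$, their values of $\log g$ at time $j$ differ by at most $Cd_j/h_j+C|\log\rho_j-\log\rho'_j|$. Summing with the help of Eq.~(\ref{rec}), the logarithms of their stretching factors over $n$ steps differ by at most
\begin{equation}
C\Big(1+\sum_{j\le n}d_j/h_j\Big).
\label{distortion}
\end{equation}

Extend $W'$ up to $\partial M$, and let $O\supset E'$ be open in it. Take $z\in E$, a companion $z'\in E'$, and a large $n$. Let $A'$ be the open arc of $W'$ around $z'$ which $T^n$ maps smoothly onto an arc of half-length $a\delta\zeta^n$. It exists because its earlier images are too short to reach $S$, and it lies in $O$ if $n$ is large. If $z_1\in E$ has a companion in $A'$, then for $j\le n$
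\begin{equation}
\dist(T^jz,T^jz_1)\le d_j\equiv2a\delta\Lambda^{-j}+Ca\delta\zeta^n\Lambda^{j-n}.
\end{equation}
Here $d_j/(\delta\zeta^j)=2a\zeta^j+Ca\zeta^{3(n-j)}$ is small and has a bounded sum. By induction on $j$, the arc of $W$ from $z$ to $z_1$ has a $j$th image of length at most $Cd_j$, which avoids $S$. By Eq.~(\ref{distortion}), the stretching factors on this arc and on $A'$ are all comparable to that at $z$. Since $d_n\le Ca\delta\zeta^n$, the points of $E$ with a companion in $A'$ have length at most $C|A'|$.

Choose one such $A'$ for each $z\in E$, and extract a countable family with the same union. Any finite family of arcs has a subfamily with the same union which covers no point more than twice. Passing to the increasing limit, $|E|\le2C|O|$, which proves Eq.~(\ref{hol}).

Each curve $\gamma_\delta(z)$ crosses the leaves $W_t$ for a set of $t$ of measure at least $c\delta$. Applying Eq.~(\ref{hol}) with $W'=W_t$ and integrating over $t$, we find that, if a measurable set $B$ contains all $\delta$-companions of the points of a measurable set $E\subset W\cap G_\delta$, then
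\begin{equation}
\mathrm{area}(B)\ge c\,\delta\,|E| .
\label{thick}
\end{equation}

We can now prove (A). Let $\Phi(z)$ list the upper and lower limits of the time averages of a countable dense family of continuous functions. Let $B$ be the preimage under $\Phi$ of a Borel set. Both $B$ and its complement are invariant and contain the companions of their points. Call a u-curve {\em full} if $|W\setminus B|=0$.

If $W_j\to W$ and $|W_j\setminus B|\to0$, then $W$ is full. Indeed, let $E$ consist of the points of $(W\cap G_\delta)\setminus B$ in a compact sub-arc interior to $W$. For large $j$, their curves $\gamma_\delta$ all cross $W_j$, so that $|E|\le C|W_j\setminus B|\to0$. We conclude by Eq.~(\ref{good}), letting $\delta\to0$.

Suppose that $B$ has positive area. By the density theorem, for each $\eta>0$ there is a u-curve with $|W\setminus B|\le\eta|W|$. For large $n$, Eq.~(\ref{growth}) gives $\|\omega_n\|\le C_0|W|$, with $C_0$ a constant. The curves shorter than $\delta_1=1/(2C_0)$ then carry at most half of $T^n_*\nu_W$. Hence there is a u-curve with $|W'|\ge\delta_1$ and $|W'\setminus B|\le2\eta|W'|$. Letting $\eta\to0$ yields a full curve of length at least $\delta_1$. By Eqs.~(\ref{good}) and (\ref{thick}), the area of $B$ is at least a constant independent of $B$. The distribution of $\Phi$ thus consists of finitely many atoms, {\em i.~e.} finitely many level sets $B_1,\dots,B_k$ of $\Phi$ have positive area and cover almost all of $M$.

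Take a curve $W$ of positive length which is full for $B_i$, and average the measures $\omega_n/|W|$ over time. The averages have bounded mass and are carried by the compact set of full curves. A weak limit $\omega$ defines a probability measure
\begin{equation}
\mu_i=\int\nu_{W'}\,d\omega(W'),\qquad\|\omega\|<\infty,
\label{srb}
\end{equation}
with $\mu_i(B_i)=1$. It gives mass at most $C\delta$ to the $\delta$-neighbourhood of $S$. Thus $T$ is continuous $\mu_i$-almost everywhere, and $\mu_i$, a limit of time averages of $T^n_*\nu_W/|W|$, is invariant. As $\Phi$ is constant on $B_i$, Birkhoff's theorem shows that $\mu_i$ is ergodic and that its basin is $B_i$.

For every $j$, each curve in the support of $\omega$ is a limit of smooth images of u-curves under $T^j$. Any two of its points with no tangency in the past therefore have $j$th preimages at distance at most $C\Lambda^{-j}$, and $\mu_i$-almost every point has no such tangency. So Eq.~(\ref{srb}) is a mixture of length measures on unstable manifolds, which is the SRB property. This proves (A).

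The proof of (B) rests on a version of Sinai's theorem which involves no invariant measure. {\em Let $f^+$ and $f^-$ be Borel functions on $M$, equal almost everywhere. Suppose that $f^+$ takes the same value at a point and its companions, and $f^-$ at a point and its past companions. Then $f^+$ is almost everywhere constant on each cylinder of $M$.}

Let $\mathcal N=\{f^+\ne f^-\}$. Call $z$ {\em typical} if it lies in some $G_\delta$ and, for every dyadic $\delta$ with $z\in G_\delta$, the curve $\gamma_\delta(z)$ meets $\mathcal N$ in zero length. Almost every point of any u-curve $W$ is typical. Indeed $|\mathcal N\cap W_t|=0$ for almost every $t$, in which case the points of $W\cap G_\delta$ with a companion in $\mathcal N\cap W_t$ have zero length, by Eq.~(\ref{hol}). The set of such pairs $(z,t)$ is a projection of a Borel set, so Fubini's theorem applies.

Let $z_0$ be a point whose forward orbit never meets $S$, and let $\eta>0$ be small. Choose $N$ so that the terms $n>N$ contribute less than $\eta\delta$ to Eq.~(\ref{good}). On a small neighbourhood $U$ of $z_0$, the first $N$ iterates are continuous and stay away from $S$. Hence, for small $\delta$,
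\begin{equation}
|W\setminus G_\delta|\le\eta\delta\qquad\mbox{for all u-curves }W\subset U.
\label{tail}
\end{equation}
Increasing $N$ and shrinking $U$, we may also assume that the slopes of all curves $\gamma_\delta(z)\subset U$ differ by less than $\eta$. This is because their $N$th images are s-curves, and Eq.~(\ref{rec}), run backwards, reduces initial differences by $\beta^N$.

Fix a u-curve $W\subset U$ and a small dyadic $\delta$. Let $p,p'\in W\cap G_\delta$ be typical points at most $2\eta\delta$ apart. Along an arc of length $c\delta$, the curve $\gamma_\delta(p)$ stays within $C\eta\delta$ of $\gamma_\delta(p')$. Take $\delta'=C'\eta\delta$, with $C'$ a large constant. Every point of that arc which lies in $G^-_{\delta'}$ then has a past companion on $\gamma_\delta(p')$. By Eq.~(\ref{good}), reversed in time, this excludes a length at most $C\delta'$. None of these constants depends on $\eta$, so we can fix $\eta$ such that $C\delta'<c\delta$.

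By Eq.~(\ref{hol}), also reversed, the points with a past companion in $\mathcal N\cap\gamma_\delta(p')$ have zero length. There are thus $w\in\gamma_\delta(p)$ and a past companion $w'\in\gamma_\delta(p')$, both outside $\mathcal N$, and
\begin{equation}
f^+(p)=f^+(w)=f^-(w)=f^-(w')=f^+(w')=f^+(p').
\end{equation}
By Eq.~(\ref{tail}), any two typical points of $W$ are joined by a chain of such pairs once $\delta$ is small. So $f^+$ is almost everywhere constant on $W$. Applying this to the two transverse foliations $\rho\equiv\rho_-$ and $\rho\equiv\rho_+$, we see that $f^+$ is almost everywhere constant near $z_0$.

By time reversal, the same holds near any interior point of $M$ with no tangency in the past. The interior points with a future tangency lie on countably many curves of negative slope, and those with a past tangency on countably many curves of positive slope. Only countably many points have both. Removing them leaves each open cylinder connected, and the statement follows.

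We apply it to the infinite billiard. Choose a reference point in each scatterer, periodically. Let $\bar x(z)$ be the abscissa of the collision point relative to it, and $\Delta(z)$ the difference of the abscissae of the reference points over the next flight. Then $X_1=\Delta+\bar x\circ T-\bar x$, so that the invertible map
\begin{equation}
(z,\xi)\mapsto(Tz,\xi+\Delta(z))\quad\mbox{preserves}\quad e^{\epsilon[\xi+\bar x(z)]}\,dm(z)\,d\xi
\label{lift}
\end{equation}
on $M\times\mathbb R$. Let $f^\pm(z,\xi)$ be the upper limits of the forward and backward time averages of $e^{-2\epsilon|\xi|}$, a function which is integrable and square integrable. By the ergodic theorems of Birkhoff and von Neumann for $\sigma$-finite measures \cite{K85}, these averages converge almost everywhere, $f^+$ is integrable, and $f^+=f^-$ almost everywhere, both being the orthogonal projection on the invariant functions.

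Companions hit the same scatterers, so the previous statement applies for almost every $\xi$. It shows that $f^+(z,\xi)=c_j(\xi)$ almost everywhere on the $j$th cylinder. To a scatterer $\Gamma$ of the plane, of type $j$ and reference abscissa $x_\Gamma$, attach the function $u_\Gamma(\xi)=c_j(\xi+x_\Gamma)$, up to null sets. By invariance of $f^+$, two scatterers joined by an open set of flights have the same function.

All the $u_\Gamma$ are in fact equal. Suppose that a free trajectory, continued through the scatterers, enters two of them. A small perturbation removes its tangencies between the two. Consecutive scatterers along it are then joined by open sets of flights, so the two functions agree. We can therefore assign to each $(x,y,\theta)\in\mathbb R^2\times S^1$ the function of any scatterer entered by its free trajectory. This assignment is locally constant, hence constant.

Comparing $\Gamma$ with a translate of different abscissa, we see that $c_j$ is periodic. It is also integrable against $e^{\epsilon\xi}d\xi$, so it vanishes. Fix $\xi$ such that $f^+(\cdot,\xi)=0$ almost everywhere. By Eqs.~(\ref{good}) and (\ref{thick}), this holds almost everywhere on every u-curve, and hence for any stationary state $\mu$, by Eq.~(\ref{srb}). Since the Birkhoff sums of $\Delta$ differ from $X_n$ by a bounded amount, dominated convergence gives $n^{-1}\sum_{j<n}\int e^{-2\epsilon|X_j|}d\mu\to0$. By Jensen's inequality,
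\begin{equation}
\sup_n\int|X_n|\,d\mu=\infty .
\label{spread}
\end{equation}

The distribution of $X_n$ thus spreads, and we show that it cannot do so against the field. Let $b>0$, and let $E$ be the set of points of $W\cap G_\delta$ with $X_n<-b$. Their companions satisfy $X_n<-b+C$ and $\cos\alpha\ge c\delta$. By Eq.~(\ref{transient}), these two conditions define a set of area at most $Ce^{-\epsilon b}/\delta$, and Eq.~(\ref{thick}) gives $|E|\le Ce^{-\epsilon b}/\delta^2$. Adding Eq.~(\ref{good}), choosing $\delta=e^{-\epsilon b/3}$ and integrating over $\omega$, we obtain
\begin{equation}
\mu(X_n<-b)\le Ce^{-\epsilon b/3}\qquad\mbox{for all }n.
\end{equation}
The negative part of $X_n$ therefore has a bounded mean, so that
\begin{equation}
\int|X_n|\,d\mu\le\int X_n\,d\mu+C=nJ_c+C .
\end{equation}
Together with Eq.~(\ref{spread}), this forces $J_c>0$.

The rest of (B) follows quickly. The functions $X_1$ and $\tau$ are bounded and continuous off $S$, so their time averages converge on the whole basin, which gives the drift velocity. The function $\log\cos\alpha$ is $\mu$-integrable, by the bound on neighbourhoods of $S$, and $\|DT^{\pm1}\|\le C/\cos(\alpha\circ T^{\pm1})$, as for any billiard map. Oseledets' theorem thus applies, and $\pm\lambda_\pm\ge\log\Lambda$. The sum of the exponents is the mean of $\log|\det DT|=-\epsilon X_1+\log\cos\alpha-\log\cos\alpha_1$, which is $-\epsilon J_c$. Finally, if the ergodic measure $\mu$ were not singular, it would have a density $\varrho$ with respect to $m$. Invariance would give $\epsilon X_n=\log\varrho\circ T^n-\log\varrho$, which is bounded in probability, contradicting $X_n/n\to J_c>0$.

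We now prove (C), by using the field to collimate a beam. While $|\theta|<\pi/2$, the quantity $Y=y+\theta/\epsilon$ is conserved in flight, $y$ tends monotonically to $Y$, and $|\sin\theta|$ decreases like $e^{-\epsilon x}$. Far from the last collision, the trajectory is thus nearly horizontal, at height $Y$.

Let a horizontal trajectory approach a disk whose top is at height $b$. If $Y\ge b$, it is not deflected. If $Y=b-u$, with $u=\sigma(1-\cos\chi)$ and $0<\chi<\pi/4$, it leaves the disk with $\theta=2\chi$, and $Y$ becomes
\begin{equation}
b+H(u),\qquad H(u)=2\chi/\epsilon-\sigma(1-\cos\chi).
\end{equation}
The function $H$ increases from $H(0)=0$, because $\epsilon\sigma<1$. Fix $0<d<\sigma/8$ and put $w=2d+H(2d)$. A disk with top at $h+2d$ then maps the interval $[h,h+w]$ of values of $Y$ into $[h+2d,h+w]$, hence into the interior of the same interval raised by $d$. By symmetry, a disk with bottom at $h+w-2d$ maps it into the interior of the interval lowered by $d$. The stretching of the reflected part of the beam is compensated by its folding onto the undeflected part.

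Choose $N$ with $Nd\ge w+d$. Line up, from left to right and at horizontal spacing $D$, first $N$ raising disks, for $h=0,d,\dots,(N-1)d$, and then $N$ lowering disks, for $h=Nd,\dots,d$. Repeat this block periodically to form a {\em row}. With $P=Nd+w+2\sigma$, the intervals $[h,h+w]$ lie in $[0,P-2\sigma]$. The interiors of the disks cover exactly the heights in $(2d-2\sigma,P-2d)$, since $(N+1)d>w-d$.

At a distance $2\sigma$ upstream of the centre of each disk, consider the set of states with $Y\in[h,h+w]$ and $|\theta|\le\eta$. Reflection on a disk is continuous, including at tangency, where the deflection vanishes. For small $\eta<\epsilon d/(4N)$, each such trajectory therefore passes the disk with $|\theta|<\pi/2$ and with $Y$ in the next interval. If $D$ exceeds some $D_0$, it reaches the next set with $|\theta|\le\eta$. An open set of trajectories is thus trapped in the row for all future times, at heights between $-d$ and $P-2\sigma+d$.

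Now stack $k$ rows at vertical spacing $P$, and repeat the stack periodically. The $i$th row has spacing $D_i=Q^iD_0$, with $Q$ a large integer and $D_0>3\sigma(k+1)$, and its disks are centred at the abscissae $3\sigma i+D_i\mathbb Z$. The array is periodic and its disks are disjoint. The heights covered by consecutive rows overlap, as $4d<2\sigma$, so every horizontal line meets the interior of a disk. Yet the disks of the other rows stay at least $2d$ away from the heights $[0,P-2\sigma]$ of a given row, and do not affect its trapped trajectories. By (A), some of those trajectories belong to the basin of a stationary state.

It remains to compare the currents. Over the first half of each block, $Y$ increases by at least $d$. There are thus between 1 and $2N$ collisions per block, one of which increases $\theta$ by at least $\epsilon d/N$. By Eq.~(\ref{motion}), the quantity $t-x$ increases during a flight by the increment of $\epsilon^{-1}\log(1+\cos\theta)$. Its increase per block therefore lies between two positive constants independent of $D_i$. For the state trapped in the $i$th row,
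\begin{equation}
D_i\le J_c\le2ND_i,\qquad c_1/D_i\le1/J_t-1\le c_2/D_i,
\end{equation}
where $c_1,c_2>0$ do not depend on $i$ or $Q$. These ranges are disjoint for large $Q$, which proves (C).

In these states every flight has $X_1\ge D_0-2\sigma$. The steady-state fluctuation relation of \cite{DRZ18} asserts that $e(\vartheta)=\lim n^{-1}\log\int e^{-\vartheta\epsilon X_n}d\mu$ exists and satisfies $e(\vartheta)=e(1-\vartheta)$, so that $e(1)=0$. Here $\int e^{-\epsilon X_n}d\mu\le e^{-n\epsilon(D_0-2\sigma)}$, and the relation fails although Eq.~(\ref{transient}) holds. That the transient and stationary relations can differ was pointed out by Cohen and Gallavotti \cite{CG99}; our example shows that this happens in a uniformly hyperbolic Lorentz gas. There is no conflict with the perturbative theorems, which fix the array before letting the field tend to zero. Table \ref{tbl} compares the two regimes.

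\begin{table}
\begin{center}
\begin{tabular}{||l||c|c||}
\hline
&Small field \cite{CELS93,DRZ18}&Whole hyperbolic regime\\
\hline
Stationary states&one&finitely many, possibly several\\
Current&positive&positive in each state\\
Contraction rate&$\epsilon J_c$&$\epsilon J_c$\\
Fluctuation relation&holds&can fail\\
\hline
\end{tabular}
\end{center}
\caption{Properties of the iso-kinetic Lorentz gas known for small fields, and their status for all fields satisfying Eq.~(\ref{convex}).}
\label{tbl}
\end{table}

To conclude, the contraction rate $\epsilon J_c$ that Barra and Gilbert located at the boundaries of the straightened billiard is well defined and strictly positive for almost every trajectory, at every field $0<\epsilon<1/\sigma$. It takes finitely many values, and for suitable arrays it does depend on the initial condition. The conformal map transfers the local properties of dispersing billiards to the thermostatted gas, and it provides the infinite invariant measure from which positivity follows, but it does not transfer ergodicity.

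Two questions remain open. Our argument gives no explicit lower bound on the current. Moreover, the arrays of (C) have large unit cells, and we have not decided whether the triangular lattice of \cite{BG07} has a single stationary state all the way up to $\epsilon=1/\sigma$.

\begin{thebibliography}{99}
\bibitem{R96} Ruelle D 1996 Positivity of entropy production in nonequilibrium statistical mechanics {\em J. Stat. Phys.} {\bf 85} 1
\bibitem{GC95} Gallavotti G and Cohen E G D 1995 Dynamical ensembles in nonequilibrium statistical mechanics {\em Phys. Rev. Lett.} {\bf 74} 2694
\bibitem{MH87} Moran B and Hoover W G 1987 Diffusion in a periodic Lorentz gas {\em J. Stat. Phys.} {\bf 48} 709
\bibitem{CELS93} Chernov N I, Eyink G L, Lebowitz J L and Sinai Ya G 1993 Steady-state electrical conduction in the periodic Lorentz gas {\em Commun. Math. Phys.} {\bf 154} 569
\bibitem{C01} Chernov N 2001 Sinai billiards under small external forces {\em Ann. Henri Poincar\'e} {\bf 2} 197
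\bibitem{CZZ13} Chernov N, Zhang H-K and Zhang P 2013 Electrical current in Sinai billiards under general small forces, arXiv:1308.5283
\bibitem{CD09} Chernov N and Dolgopyat D 2009 Anomalous current in periodic Lorentz gases with infinite horizon {\em Russian Math. Surveys} {\bf 64} 651
\bibitem{DRZ18} Demers M F, Rey-Bellet L and Zhang H-K 2017 Fluctuation of the entropy production for the Lorentz gas under small external forces, arXiv:1712.01112
\bibitem{DM96} Dettmann C P and Morriss G P 1996 Hamiltonian formulation of the Gaussian isokinetic thermostat {\em Phys. Rev. E} {\bf 54} 2495
\bibitem{W00} Wojtkowski M P 2000 W-flows on Weyl manifolds and Gaussian thermostats {\em J. Math. Pures Appl.} {\bf 79} 953
\bibitem{W02} Wojtkowski M P 2002 Weyl manifolds and Gaussian thermostats {\em Proc. ICM Beijing}, arXiv:math/0304461
\bibitem{BG07} Barra F and Gilbert T 2007 Non-equilibrium Lorentz gas on a curved space {\em J. Stat. Mech.} L01003
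\bibitem{D14} Dettmann C P 2014 Diffusion in the Lorentz gas, arXiv:1402.7010, section 3.3.3
\bibitem{DP07} Dairbekov N S and Paternain G P 2006 Entropy production in Gaussian thermostats, arXiv:math/0601039
\bibitem{P92} Pesin Ya B 1992 Dynamical systems with generalized hyperbolic attractors: hyperbolic, ergodic and topological properties {\em Ergod. Theory Dyn. Syst.} {\bf 12} 123
\bibitem{S92} Sataev E A 1992 Invariant measures for hyperbolic maps with singularities {\em Russian Math. Surveys} {\bf 47} 191
\bibitem{S70} Sinai Ya G 1970 Dynamical systems with elastic reflections {\em Russian Math. Surveys} {\bf 25} 137
\bibitem{CM06} Chernov N and Markarian R 2006 {\em Chaotic Billiards} (Providence: American Mathematical Society)
\bibitem{L03} Lenci M 2003 Aperiodic Lorentz gas: recurrence and ergodicity {\em Ergod. Theory Dyn. Syst.} {\bf 23} 869
\bibitem{LY73} Lasota A and Yorke J A 1973 On the existence of invariant measures for piecewise monotonic transformations {\em Trans. Amer. Math. Soc.} {\bf 186} 481
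\bibitem{K85} Krengel U 1985 {\em Ergodic Theorems} (Berlin: de Gruyter), chapter 1
\bibitem{CG99} Cohen E G D and Gallavotti G 1999 Note on two theorems in nonequilibrium statistical mechanics {\em J. Stat. Phys.} {\bf 96} 1343
\end{thebibliography}

\end{document}
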